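\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Sym}{Sym}

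\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Cuspidal modules and duality]{Cuspidal modules and duality for symplectic representations and arbitrary Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $K$ act on a finite-dimensional Lie algebra. We prove that an admissible module is cuspidal exactly when a canonical morphism identifies its homological dual with its contragredient, and that it then has Gelfand--Kirillov dimension $\dim K$, up to the central torus acting trivially. We apply this to the Weyl algebra of a symplectic representation which need not have an invariant Lagrangian subspace. The simple equivariant modules with nilpotent singular support are finite in number, and each is a subquotient of a module induced from a cuspidal one. The same subquotient theorem holds for every Harish-Chandra pair, whether or not the Lie algebra is reductive. For quivers, it specializes to the microlocal characterization conjectured by Lusztig.
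\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main results}\label{main}
The perverse sheaves giving Lusztig's canonical basis are obtained by parabolic induction from a torus, and their singular support is nilpotent \cite{Lu91}. Lusztig conjectured that for a loop-free quiver there are no other simple equivariant perverse sheaves with nilpotent singular support. Hennecart \cite{He} proved this for affine quivers using their representation theory, and proved an analogue for $g$-loop quivers.

Nilpotency is a condition on the cotangent bundle as a symplectic representation. The underlying question therefore makes sense even when that representation is not a cotangent bundle and no perverse sheaves are available: to what extent does nilpotency of the singular support force a module to be induced? We answer it in this generality.

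Let $K$ be a connected reductive group, $M$ a symplectic representation of $K$, and $W$ the Weyl algebra of $M$. Let $\mu_M:\fk\to\mathfrak{sp}(M)\subset W$ be the symmetrized quadratic map. Fix a character $c$ of $\fk$ and put $\mu=\mu_M+c$. A \emph{Harish-Chandra module} is a $W$-module with a compatible rational action of $K$ whose differential is $\mu$. It is \emph{nilpotent} if it is finitely generated and its singular support lies in the null cone of $M$.

For a cocharacter $\lambda$ of $K$, let $K_\lambda$ be its centralizer, $M_\lambda$ its fixed space, and $\fu_\lambda\subset M$ the sum of its positive weight spaces, an abelian Lie subalgebra of $W$. We call $\lambda$ \emph{inert} if $K_\lambda=K$ and $\fu_{\pm\lambda}=0$. The inert cocharacters generate a central torus $T_0$, and we put $d(K)=\dim K/T_0$. A module $V$ is \emph{cuspidal} if
\begin{equation}\label{cusp}
 H_*(\fu_\lambda,V)=0\quad\text{for every $\lambda$ which is not inert.}
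\end{equation}
Section \ref{induction} defines induction functors $\Ind_{\lambda,j}$ from modules for $(M_\lambda,K_\lambda)$ to modules for $(M,K)$.

\begin{theorem}\label{thmW}
Let $M$ be any symplectic representation of $K$, and $c$ any character of $\fk$.
\begin{enumerate}
\item Every simple nilpotent module is a subquotient of $\Ind_{\lambda,j}Z$, for some $\lambda$, some $j$, and some simple nilpotent cuspidal module $Z$ for $(M_\lambda,K_\lambda)$.
\item If there is a nonzero nilpotent cuspidal module, then $\dim M=2d(K)$.
\item Nilpotent modules have finite length, and there are finitely many simple ones.
\item There are no nonsplit extensions between a cuspidal and a non-cuspidal simple nilpotent module. A simple nilpotent module is cuspidal if and only if it is not a subquotient of any $\Ind_{\lambda,j}Z$ with $Z$ nilpotent and $\lambda$ not inert.
\end{enumerate}
\end{theorem}

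The theorem comes from a duality which does not involve the symplectic form. Let $\fh$ be any Lie algebra of finite dimension $n$ on which $K$ acts by automorphisms, and let $U=U(\fh)$. An \emph{equivariant module} is an $\fh$-module with a compatible rational action of $K$. It is \emph{admissible} if its $K$-multiplicities are finite, and its \emph{contragredient} $V^\vee$ is its $K$-finite dual. Let $\fu_\lambda\subset\fh$ be the sum of the positive weight spaces of $\lambda$, and define inert cocharacters, $d(K)$ and cuspidal modules as above. We write $\Dim$ for Gelfand--Kirillov dimension.

\begin{theorem}\label{thmD}
Assume that $T_0$ is trivial, and let $r=\dim K$. For an admissible module $V$ and an $\fh$-module $N$, there is a natural morphism
\[
 \eta_{V,N}:\RHom_U(V^\vee,N)\longrightarrow C^\bullet(\fh,V\otimes N)[r].
\]
It is an isomorphism for all $N$ if and only if $V$ is cuspidal. If $V$ is nonzero and cuspidal, then $V^\vee$ is cuspidal, both modules are finitely generated, $\Dim V=r$, and
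\[
 \Ext^q_U(V^\vee,U)\simeq\begin{cases}V\otimes\ext^n\fh^*& q=n-r,\\ 0&q\neq n-r.\end{cases}
\]
\end{theorem}

A \emph{Harish-Chandra pair} is a pair $(\fh,K)$ as above with an equivariant embedding $\fk\subset\fh$ whose adjoint action is the differential of the action of $K$.

\begin{theorem}\label{thmP}
Let $(\fh,K)$ be any Harish-Chandra pair. Every simple admissible $(\fh,K)$-module is a subquotient of some $\Ind_{\lambda,j}Z$, where $Z$ is a simple admissible cuspidal module for the centralizer pair $(\fh_\lambda,K_\lambda)$. Moreover $\Dim Z=d(K_\lambda)$, computed for the action on $\fh_\lambda$.
\end{theorem}

For a quiver, the numerical condition in Theorem \ref{thmW}(2) and a computation at one vertex rule out all cuspidal data other than the torus. This brings us back to the question studied in \cite{He}.

\begin{cor}\label{corQ}
For a loop-free quiver, a simple equivariant perverse sheaf on a representation space whose singular support lies in Lusztig's nilpotent variety is a Lusztig sheaf.
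\end{cor}

\subsection{Analogy with character sheaves and with representations of reductive groups}
Theorem \ref{thmW} is modelled on the generalized Springer correspondence \cite{Lu84} and on the microlocal characterization of character sheaves \cite{MV}. For semisimple $K$, the representation $M=T^*\fk$ satisfies the equality in (2), in agreement with the existence of cuspidal sheaves on Lie algebras.

Theorem \ref{thmP} has two classical predecessors, both with $\fh$ reductive. When $\fk$ is a Cartan subalgebra, Fernando \cite{Fe} reduced simple weight modules to torsion-free ones. When $\fk$ is symmetric, Vogan \cite{Vo} reduced simple modules by cohomological induction to quasi-split groups. For other reductive subalgebras, Penkov and Zuckerman \cite{PZ} classified the admissible modules with generic minimal $K$-type. In their settings these results are more precise than ours.

For a $p$-adic group, homological duality and contragredient duality agree up to a shift on cuspidal representations. Bernstein, Bezrukavnikov and Kazhdan \cite{BBK} compare the two dualities in general by means of the wonderful compactification. Gaitsgory and Yom Din \cite{GY} obtain an analogue for symmetric pairs. Theorem \ref{thmD} is a statement of this kind for an arbitrary Lie algebra.

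\subsection{Steps of the proof}
The graphs of the automorphisms $k\in K$ of $\fh$ form a family of subalgebras of $\fh\oplus\fh$, which extends over a compactification $\Kb$ of $K$. Their cochain complexes with coefficients in $V\otimes N$ form a complex of sheaves on $\Kb$. Allowing poles along the boundary computes the target of $\eta$. Imposing zeros computes its source, by Serre duality, and this accounts for the shift by $\dim K$. For cuspidal $V$ the complex is acyclic on the boundary, so the two computations agree.

To prove the subquotient theorems, we take for $N$ a complex which detects a given simple module, and pass to a smallest centralizer on which it is still nonzero. The boundary is then acyclic because of $N$. Comparing extreme cohomological degrees produces a simple module for which $\eta$ is invertible, and this module is cuspidal.

The idea of comparing the two dualities through a compactification is taken from \cite{BBK}. For $\fh=\fk$, the family of subalgebras is the classical one of \cite{DP}, and it is used to study asymptotics of $\mathcal D$-modules in \cite{BG}. For a torus, the argument is close to the criterion for finite domination by Novikov homology \cite{Ra}.

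\subsection{Contents of the paper}
Section \ref{admissible} contains the properties of admissible modules and of induction that we need. Section \ref{duality} proves Theorem \ref{thmD}. Section \ref{subquotient} proves Theorem \ref{thmP} and the first two parts of Theorem \ref{thmW}. The last two parts are proved in Section \ref{finiteness}, and Section \ref{quivers} treats quivers. The appendix recalls homological properties of enveloping algebras.

\subsection{Remark}
The contribution of this paper is Theorem \ref{thmD}, together with the fact that Theorems \ref{thmW} and \ref{thmP} require neither a polarization of $M$ nor reductivity of $\fh$. Corollary \ref{corQ} is included as an illustration. Another approach to it, due to Webster and based on unpublished work of Baranovsky and Ginzburg, is discussed in the introduction of \cite{He}. We do not classify cuspidal modules, and we do not prove that the pair $(\lambda,Z)$ is unique in any sense. The semi-nilpotent varieties attached in \cite{He} to quivers with loops are not contained in the null cone, and they are not treated here.

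\subsection{Notations}
The ground field is $\C$. A \emph{type} is an irreducible representation $\gamma$ of $K$, and $|\gamma|$ is the norm of its highest weight. The $\gamma$-isotypic component of $V$ is $V_\gamma$. For a cocharacter $\lambda$ we write
\[
 \fh=\fu_{-\lambda}\oplus\fh_\lambda\oplus\fu_\lambda,\qquad \fq_\lambda=\fh_\lambda\oplus\fu_\lambda .
\]
Modules over $\fh_\lambda$ are inflated to $\fq_\lambda$. The Chevalley--Eilenberg complexes are $C_\bullet$ and $C^\bullet$. We use Shapiro's lemma, Poincar\'e duality and the Hochschild--Serre spectral sequences freely; see \cite{KV}.

For a left $U$-module $V$, the complex $C^\bullet(\fh,V\otimes U)$ has cohomology only in degree $n$, where it is the right module $V^\sharp=V\otimes\ext^n\fh^*$. We use the equivalence $V\mapsto V^\sharp$ to regard $E^q(X)=\Ext^q_U(X,U)$ as a left module. Note that $C^\bullet(\fh,V\otimes N)\simeq V^\sharp\otimes^L_UN[-n]$.

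\section{Admissible modules, induction and restriction}\label{admissible}

\subsection{Admissibility and the null cone}

\begin{lemma}\label{growth}
Let $V\neq0$ be a finitely generated equivariant module.
\begin{enumerate}
\item $V$ is admissible if and only if its associated variety lies in the null cone of $\fh^*$.
\item In that case $\sum_{|\gamma|\leq R}\dim V_\gamma\asymp R^{\Dim V}$. In particular $\Dim V^\vee=\Dim V$ whenever $V^\vee$ is finitely generated.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a $K$-stable good filtration $F$, and let $B$ be the quotient of $\Sym\fh$ by the annihilator of $\gr V$. Each isotypic component of $\gr V$ is finite over $B^K$, and $B^K$ acts faithfully on a finite sum of such components. So $V$ is admissible exactly when $\dim B^K<\infty$. This is (1).

The types in $F_mV$ have norm at most $C(m+1)$ for some constant $C$. For (2) it suffices to prove conversely that $V_\gamma\subset F_mV$ when $m\geq C(|\gamma|+1)$. The highest weight vectors of $B$ span a finitely generated algebra, and those of $\gr V$ span a finite module over it. Choose algebra generators $b_1,\dots,b_s$ which are homogeneous of positive degree and are weight vectors. A nonconstant monomial of weight zero in the $b_i$ is $K$-invariant, hence nilpotent. Thus, for each subset $J$, either the weights of the $b_j$ with $j\in J$ lie in an open half-space, or $\prod_{j\in J}b_j$ is nilpotent. There is therefore an integer $e$ such that, in any nonzero monomial, the generators of exponent at least $e$ have their weights in an open half-space. It follows that the degree of a nonzero monomial is bounded by an affine function of the norm of its weight. This proves the claim.
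\end{proof}

\subsection{The two settings}\label{settings}
We treat the following situations together. Each comes with a quotient $A$ of $U$ and an equivariant Lie algebra map $\mu:\fk\to A$ generating the action of $K$.
\begin{itemize}
\item[(P)] $(\fh,K)$ is a Harish-Chandra pair, $A=U$, and $\mu$ is the inclusion.
\item[(W)] $\fh=M\oplus\C z$ is the Heisenberg algebra, $A=U/(z-1)=W$, and $\mu=\mu_M+c$.
\end{itemize}
A \emph{Harish-Chandra module} is an equivariant $A$-module on which the differential of the action of $K$ is $\mu$. Its $\fh$-submodules are automatically $K$-stable. By Lemma \ref{growth}, the nilpotent modules in case (W) are the finitely generated admissible Harish-Chandra modules.

A cocharacter $\lambda$ determines a \emph{Levi datum} $(\fh_\lambda,K_\lambda)$ of the same kind. In case (W) we give it the character
\[
 c_\lambda(x)=c(x)-\tfrac12\tr(x,\fu_\lambda).
\]
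Let $\nu$ be a cocharacter of $K_\lambda$, and put $\lambda'=m\lambda+\nu$ with $m\gg0$. The Levi datum of $\nu$ in $(\fh_\lambda,K_\lambda)$ is then the Levi datum of $\lambda'$, and
\begin{equation}\label{trans}
 \fq_{\lambda'}=(\fq_\nu\cap\fh_\lambda)\oplus\fu_\lambda .
\end{equation}

\begin{lemma}\label{holonomic}
In case (W), nilpotent modules are holonomic, and hence have finite length.
\end{lemma}
\begin{proof}
The singular support lies in the null cone and in the zero fibre $Y$ of the moment map. By the Hilbert--Mumford criterion, this intersection is a finite union of sets $K\cdot(\fu_\lambda\cap Y)$. If $S\subset\fu_\lambda\cap Y$ is smooth and $m\in S$, then $T_mS$ is isotropic and both $T_mS$ and $\fk m$ are orthogonal to $\fk m$. So the map $K\times S\to M$ has rank at most $\frac12\dim M$.
\end{proof}

\begin{lemma}\label{duals}
If $V$ is a simple admissible Harish-Chandra module, then $V^\vee$ is a simple $\fh$-module, and each $E^q(V^\vee)$ is a finitely generated admissible Harish-Chandra module.
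\end{lemma}
\begin{proof}
Taking orthogonals reverses the lattices of submodules of $V$ and $V^\vee$, so $V^\vee$ is simple. The modules $E^q(V^\vee)$ are admissible by Lemmas \ref{growth} and \ref{auslander}. Regard $V^\vee$ as a right $A$-module. Then $E^q(V^\vee)$ is $\Ext^q_A(V^\vee,A)\otimes\ext^n\fh$ in case (P), and $\Ext_A^{q-1}(V^\vee,A)$ in case (W). For $x\in\fk$, the difference between the two actions of $x$ on an equivariant $A$-module is $A$-linear. On an equivariant resolution of $V^\vee$ by free modules of finite rank, this difference lifts zero, so it is null-homotopic. The same then holds on the dual complex.
\end{proof}

\subsection{Restriction}

\begin{lemma}\label{jacquet}
If $V$ is an admissible Harish-Chandra module, then each $H_i(\fu_{-\lambda},V)$ is an admissible Harish-Chandra module for the Levi datum of $\lambda$.
\end{lemma}
\begin{proof}
Put $\fu=\fu_{-\lambda}$, and let $\fn$ be the sum of the negative weight spaces in $\fk$. In case (P) only admissibility needs proof. By the spectral sequence of the subalgebra $\fn\subset\fu$, the $K_\lambda$-module $H_*(\fu,V)$ is a subquotient of $\ext^\bullet(\fu/\fn)\otimes H_*(\fn,V)$. By Kostant's theorem, a given type of $K_\lambda$ occurs in $H_*(\fn,\gamma)$ for at most one $\gamma$. So the multiplicities are finite.

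In case (W), write $M=M_\lambda\oplus M'$ with $M'=\fu_\lambda\oplus\fu$, and let $x\in\fk_\lambda$. Choose a basis $p_i$ of $\fu$ and elements $q_i\in\fu_\lambda$ with $[q_i,p_j]=\delta_{ij}$. Then
\[
 \mu_{M'}(x)=\sum_i(xp_i)q_i+\tfrac12\tr(x,\fu).
\]
On the Koszul complex $\ext^\bullet\fu\otimes V$, the operator $\sum_i(xp_i\wedge\,\cdot\,)\otimes q_i$ is a homotopy between $x\otimes1+1\otimes\mu_{M'}(x)$ and the scalar $\frac12\tr(x,\fu)$. Hence $H_*(\fu,V)$ is a Harish-Chandra module with character $c_\lambda$. In particular $\lambda$ acts on it with a single weight $a$.

Now regard $V$ as a module for the pair $(\fk\ltimes\fh,K)$. By case (P), $H_*(\fn\ltimes\fu,V)$ is admissible. In the spectral sequence with second page $H_p(\fn,H_q(\fu,V))$, the part of weight $a$ is the column $p=0$, and this column equals $H_*(\fu,V)$. So $H_*(\fu,V)$ is admissible.
\end{proof}

\subsection{Induction}\label{induction}
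For an $A$-module $X$, view $\C[K]\otimes X$ as the space of regular maps $f:K\to X$. It is an equivariant $A$-module, with $K$ acting by left translation and $(af)(k)=(k^{-1}a)f(k)$. These actions commute with the action of $\fk$ given by
\[
 (\rho(x)f)(k)=\tfrac{d}{dt}\big|_{t=0}f(ke^{tx})+\mu(x)f(k).
\]
Taking homology with respect to $\rho$, we set
\[
 \Av_jX=H_j(\fk,\C[K]\otimes X),\qquad
 \Ind_{\lambda,j}Z=\Av_j\big(U\otimes_{U(\fq_\lambda)}Z\big),
\]
where $Z$ is a Harish-Chandra module for the Levi datum of $\lambda$. The $\Av_j$ are the usual averaging functors, and their values are Harish-Chandra modules. In case (P) they are the derived Bernstein functors from the trivial group to $K$, see \cite{KV}. If $X$ is already a Harish-Chandra module, the substitution $f(k)\mapsto kf(k)$ gives
\begin{equation}\label{avHC}
 \Av_jX\simeq H_j(\fk)\otimes X .
\end{equation}

\begin{lemma}\label{types}
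Fix $\lambda$, an integer $a$ and a type $\gamma$. There is a finite-dimensional representation $R$ of $K_\lambda$ such that, whenever $\lambda$ acts on $Z$ with weight $a$, the multiplicity of $\gamma$ in $\bigoplus_j\Ind_{\lambda,j}Z$ is at most $\dim(R\otimes Z)^{K_\lambda}$.
\end{lemma}
\begin{proof}
Let $X=U\otimes_{U(\fq_\lambda)}Z$. As a $K_\lambda$-module it is $\Sym(\fu_{-\lambda})\otimes Z$, and the differential of this action is $\mu$. In case (W) this follows from the definition of $c_\lambda$. The multiplicity space of $\gamma$ is $H_*(\fk,\gamma^*\otimes X)$. The connected group $K_\lambda$ acts trivially on it, so it is a subquotient of
\[
 \big(\ext^\bullet\fk\otimes\gamma^*\otimes\Sym(\fu_{-\lambda})\otimes Z\big)^{K_\lambda}.
\]
Take for $R$ the part of weight $-a$ in the product of the first three factors.
\end{proof}

\begin{lemma}\label{test}
Let $V_0$ be a simple Harish-Chandra module. There is a bounded complex $N$ of equivariant $\fh$-modules such that, for every $A$-module $X$,
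\[
 H_*(\fh,X\otimes N)\neq0\iff V_0\text{ is a subquotient of some }\Av_jX .
\]
\end{lemma}
\begin{proof}
Let $I$ be an injective hull of $V_0$ among equivariant $A$-modules. Its $K$-finite dual $I^\vee=\bigoplus_\gamma(I_\gamma)^*$ is a right $A$-module. For an equivariant $A$-module $Y$, put $t(Y)=(I^\vee\otimes_AY)^K$. The natural map $t(Y)\to\Hom_{A,K}(Y,I)^*$ is bijective when $Y=A\otimes\gamma$. Since $A$ is noetherian, it is bijective for every finitely generated $Y$. As $t$ commutes with filtered colimits, it is exact, and $t(Y)\neq0$ exactly when $V_0$ is a subquotient of $Y$.

Let $N=t\big(C_\bullet(\fk,\C[K]\otimes A)\big)$. Right multiplication makes it a complex of right $A$-modules, which we view as left $\fh$-modules by the antipode. It is equivariant for the action induced by $(gf)(k)=g\cdot f(kg)$ and the adjoint action on $\ext^\bullet\fk$. We have
\[
 N\otimes_AX=t\big(C_\bullet(\fk,\C[K]\otimes X)\big).
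\]
So the terms of $N$ are flat over $A$, and $H_j(N\otimes_AX)=t(\Av_jX)$. Finally, $H_*(\fh,X\otimes N)$ is the homology of $N\otimes_A(A\otimes^L_UX)$. The homology of $A\otimes^L_UX$ is $X$ in degree $0$ in case (P), and $X$ in degrees $0$ and $1$ in case (W). Looking at the lowest nonzero degree, we see that $H_*(\fh,X\otimes N)$ vanishes exactly when $N\otimes_AX$ is acyclic.
\end{proof}

\section{Proof of the duality theorem}\label{duality}
In this section $\fh$ is any Lie algebra with an action of $K$, the torus $T_0$ is trivial, and $r=\dim K$.

\subsection{A family of subalgebras}
For $k\in K$, let $\GG_k=\{(kx,x):x\in\fh\}\subset\fh\oplus\fh$. Embed $K$ in some $\mathrm{SL}(E)$, and take its closure in $\PP(\End E\oplus\C)\times\Gr(n,\fh\oplus\fh)$, the second component being $k\mapsto\GG_k$. Let $\Kb$ be a projective $K\times K$-equivariant resolution of this closure which is an isomorphism over $K$. The tautological bundle gives an equivariant subbundle $\GG\subset(\fh\oplus\fh)\otimes\OO_{\Kb}$ whose fibres are Lie subalgebras.

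There is an ample effective divisor $D$ with support $\Kb\setminus K$. Indeed, $\operatorname{Pic}K$ is finite, so some ample divisor is supported in the boundary. Add to it a large multiple of the pullback of the hyperplane at infinity. The divisor $D$ is invariant because $K$ is connected.

\begin{lemma}\label{fibres}
Let $F\supset\C$ be an algebraically closed field and $x\in D(F)$. Then $\GG_x$ is conjugate under $K(F)\times K(F)$ to $\fs_\lambda\otimes F$ for some $\lambda\neq0$, where
\[
 \fs_\lambda=(\fu_{-\lambda}\times0)\oplus\{(y,y):y\in\fh_\lambda\}\oplus(0\times\fu_\lambda).
\]
\end{lemma}
\begin{proof}
The point $x$ is the limit of an element of $K(F((t)))$. By the Cartan decomposition, this element is $k_1(t)\lambda(t)k_2(t)^{-1}$ with $k_1,k_2\in K(F[[t]])$. We have $\lambda\neq0$ because $x\notin K(F)$. The limit of $\GG_{\lambda(t)}$ is $\fs_\lambda$, so $\GG_x=(k_1(0),k_2(0))\cdot\fs_\lambda$.
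\end{proof}

Note that $\fu_{-\lambda}\times0$ is an ideal of $\fs_\lambda$, with quotient $\fq_\lambda$.

\subsection{Construction of the morphism}
Let $V$ be admissible and let $N$ be a bounded complex of $\fh$-modules. Then $\fh\oplus\fh$ acts on $V\otimes N$. For $m\in\mathbf Z$, the cochain complexes of the fibres of $\GG$ form a bounded complex of flat quasi-coherent sheaves
\[
 \CC_m=\ext^\bullet\GG^*(mD)\otimes V\otimes N
\]
with $\OO$-linear differential. It is equivariant under $K\times1$, and under $K\times K$ if $N$ is equivariant. Put
\[
 F_m(N)=R\Gamma(\Kb,\CC_m)^{K\times1}.
\]
To make this functorial at the level of complexes, embed $\Kb$ equivariantly in a projective space. Let $Y\to\Kb$ be the variety of pairs consisting of a point of $\Kb$ and a hyperplane avoiding it. It is an affine variety and a bundle of affine spaces over $\Kb$. We compute $R\Gamma$ as the sections on $Y$ of the relative de Rham complex.

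The colimit of the $\CC_m$ is the direct image of $\CC_0|_K$. The variety $K$ is affine, and left-invariant sections on $K$ are determined by their value at $1$. Hence
\begin{equation}\label{colim}
 \varinjlim_m F_m(N)\simeq C^\bullet(\fh,V\otimes N).
\end{equation}

For $m\gg0$, the bundles $\ext^p\GG^*(-mD)$ have cohomology only in degree $r$. Let $\omega$ be the canonical bundle of $\Kb$, and put
\[
 B^p_m=\big(H^0(\Kb,\ext^p\GG\otimes\omega(mD))\otimes V^\vee\big)^{K\times1}.
\]
This space is finite-dimensional because $V$ is admissible. Serre duality gives
\[
 F_{-m}(N)\simeq T_m[-r],\qquad T_m=\Hom_\C(B^\bullet_m,N).
\]
The $B^p_m$ increase with $m$, so the maps $T_{m+1}\to T_m$ are surjective. After trivializing $\omega|_K$ by an invariant form, the union of the $B^p_m$ is $\ext^p\fh\otimes V^\vee$. The differential of $\CC_m$ is a sum of products of bundle maps with operators on $V$ or $N$. Serre duality transposes the bundle maps and the operators on $V$. The limiting differential is therefore the Chevalley--Eilenberg differential of $\Hom_\C(V^\vee,N)$, and
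\begin{equation}\label{lim}
 \varprojlim_mT_m=C^\bullet(\fh,\Hom_\C(V^\vee,N))=\RHom_U(V^\vee,N).
\end{equation}
We define $\eta_{V,N}$ as the composite
\[
 \RHom_U(V^\vee,N)\to T_m\simeq F_{-m}(N)[r]\to F_m(N)[r]\to C^\bullet(\fh,V\otimes N)[r].
\]
It does not depend on $m\gg0$.

The construction is natural in $N$, so $\eta_{V,U}$ is a morphism in the derived category of right $U$-modules. Suppose that $V^\vee$ is finitely generated, hence perfect. Replacing $N$ by a bounded projective resolution, we obtain
\begin{equation}\label{tensor}
 \eta_{V,N}=\eta_{V,U}\otimes^L_UN .
\end{equation}

\subsection{Two lemmas}

\begin{lemma}\label{iso}
Suppose that $V$ is cuspidal, or that $N$ is equivariant and $H^*(\fs_\lambda,V\otimes N)=0$ for all $\lambda\neq0$. Then all the maps $F_{m-1}(N)\to F_m(N)$ are quasi-isomorphisms, and $\eta_{V,N}$ is an isomorphism.
\end{lemma}
\begin{proof}
By Lemma \ref{fibres}, the fibre of $\CC_m$ at every geometric point of $D$ is acyclic. Under the first hypothesis this follows from the spectral sequence of the ideal conjugate to $\fu_{-\lambda}\times0$, which acts only on $V$. Under the second it follows from equivariance. A bounded complex of flat modules on a noetherian scheme is acyclic if all its fibres are, by noetherian induction. So $\CC_m/\CC_{m-1}=\CC_m|_D$ is acyclic, which gives the first assertion. The $T_m$ then form a tower of surjective quasi-isomorphisms, and \eqref{colim} and \eqref{lim} give the second.
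\end{proof}

Let $\Omega$ be the finite set of types whose duals occur in $H^*(\Kb,\ext^\bullet\GG^*)$, for the action of either factor of $K\times K$.

\begin{lemma}\label{zero}
If $N$ is an equivariant module containing no type of $\Omega$, then $\eta_{V,N}$ is zero on cohomology for every admissible $V$.
\end{lemma}
\begin{proof}
Let $\tau$ be a type. Write $\tau_1$ and $\tau_2$ for the trivial bundle on $\Kb$ with fibre $\tau$, on which $K\times K$ acts through the first and the second factor respectively. Over $K$, the map $v\mapsto kv$ is an equivariant isomorphism $\tau_2\to\tau_1$. For $m\gg0$, this map and its inverse have poles bounded by $mD$. So the natural map factors as
\[
 \CC_{-m}\otimes\tau_2\longrightarrow\CC_0\otimes\tau_1\longrightarrow\CC_m\otimes\tau_2 .
\]
By the hypothesis on $N$, the complex $R\Gamma(\CC_0\otimes\tau_1)^{1\times K}$ is acyclic. Therefore $H^*F_{-m}(N)\to H^*F_m(N)$ vanishes on the $\tau^*$-isotypic component for the action of $1\times K$. The image of $\eta_{V,N}$ in the rational $K$-module $H^*(\fh,V\otimes N)$ thus has zero projection to every isotypic component.
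\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
If $V$ is cuspidal, then $\eta_{V,N}$ is an isomorphism by Lemma \ref{iso}.

Conversely, suppose that $\eta_{V,N}$ is an isomorphism for all $N$. Let $\lambda\neq0$, which we may assume to be injective. The module $X=U/U\fu_\lambda$ is graded by the weights of $\lambda$, and these weights are nonpositive. Shift the grading so that all of them are smaller than the weights of $\lambda$ on the types in $\Omega$. Let
\[
 N=\{f\in\C[K]\otimes X:f(k\lambda(t))=t^{-1}\cdot f(k)\},
\]
with $K$ acting by left translation and $(xf)(k)=(k^{-1}x)f(k)$. By Frobenius reciprocity, $N$ contains no type of $\Omega$. Lemma \ref{zero} then gives $H^*(\fh,V\otimes N)=0$. But this space is the representation of $K$ induced from the $\C^*$-module $H^*(\fh,V\otimes X)$, and this induction is exact and faithful. So $H^*(\fh,V\otimes X)=0$. By Poincar\'e duality and Shapiro's lemma, $H_*(\fu_\lambda,V)=0$.

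Now let $V$ be nonzero and cuspidal. The functor $\Hom_U(V^\vee,-)\simeq H^r(\fh,V\otimes-)$ commutes with filtered colimits, so $V^\vee$ is finitely generated. Taking $N=U$ gives the formula for $\Ext^q_U(V^\vee,U)$. Hence $V$ is finitely generated, and Lemmas \ref{auslander} and \ref{growth} give $\Dim V=\Dim V^\vee=r$.

It remains to show that $V^\vee$ is cuspidal. Let $\lambda\ne0$, and let $X'$ be the graded dual of $X=U/U\fu_\lambda$. Its weights are bounded below, so it is a union of finite-dimensional nilpotent $\fu_{-\lambda}$-modules. The spectral sequence of the subalgebra $\fu_{-\lambda}\subset\fh$ gives $H^*(\fh,V\otimes X')=0$. Therefore $C^\bullet(\fh,\Hom_\C(V^\vee,X'))$ is acyclic. The homogeneous cochains of a given weight form a direct summand of this complex. These summands are the duals of the weight components of $C_\bullet(\fh,V^\vee\otimes X)$. Thus $H_*(\fu_\lambda,V^\vee)=0$. \qed

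\begin{cor}\label{window}
A nonzero admissible cuspidal module contains a type of $\Omega$.
\end{cor}
\begin{proof}
Otherwise $F_0(U)$ is acyclic, whereas $F_0(U)\simeq V^\sharp[-n]$ by Lemma \ref{iso} and \eqref{colim}.
\end{proof}

\subsection{The inert torus}\label{inert}
When $T_0$ is not trivial, choose a connected normal subgroup $K'$ such that $K'\times T_0\to K$ is an isogeny. Then $\dim K'=d(K)$, and $K'$ has no nonzero inert cocharacter. Let $V$ be a simple admissible Harish-Chandra module. The torus $T_0$ acts on $V$ by a character, so $V$ is admissible for $K'$, with the same contragredient. It is cuspidal for $K$ if and only if it is cuspidal for $K'$. The results of this section therefore apply to $V$, with $r=d(K)$.

\section{Proof of the subquotient theorems}\label{subquotient}
We work in either of the settings (P) and (W).

\subsection{Detection of a cuspidal module}

\begin{proposition}\label{detect}
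Let $N$ be a bounded complex of equivariant $\fh$-modules, and put $h^i(V)=H^i(\fh,V\otimes N)$. Assume the following.
\begin{enumerate}
\item[(a)] $H_*(\fq_\nu,Z\otimes N)=0$ for every non-inert $\nu$ and every admissible Harish-Chandra module $Z$ for the Levi datum of $\nu$.
\item[(b)] Every finitely generated admissible Harish-Chandra module has a finite filtration each of whose quotients is simple or is killed by $h^*$.
\end{enumerate}
If $h^*$ is nonzero on some admissible Harish-Chandra module, then it is nonzero on a simple cuspidal one. In case (W), every simple nilpotent module $V$ with $h^*(V)\neq0$ is cuspidal.
\end{proposition}
\begin{proof}
Let $\mathcal S$ be the set of simple admissible Harish-Chandra modules on which $h^*$ is nonzero. It is nonempty by (b), since $h^*$ commutes with filtered colimits. We use the group $K'$ of Section \ref{inert} and put $r=d(K)$.

Let $V\in\mathcal S$, and let $\nu$ be a nonzero cocharacter of $K'$. There is a spectral sequence
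\[
 H^*\big(\fq_\nu,H^*(\fu_{-\nu},V)\otimes N\big)\Longrightarrow H^*(\fs_\nu,V\otimes N).
\]
Its left side vanishes by (a), Lemma \ref{jacquet} and Poincar\'e duality. The one-dimensional twists introduced by Poincar\'e duality are Harish-Chandra modules in case (P), and are trivial Lie algebra modules in case (W). By Lemma \ref{iso}, $\eta_{V,N}$ is an isomorphism.

Put $\Sigma V=\RHom_U(V^\vee,U)[n-r]$, regarded as a complex of left modules. Then $\eta_{V,U}$ is a morphism $\eta:\Sigma V\to V$, and by \eqref{tensor} it induces an isomorphism on $h^*$. We obtain a spectral sequence
\begin{equation}\label{ss}
 h^p(H^i\Sigma V)\Longrightarrow h^{p+i}(V).
\end{equation}
By Lemma \ref{duals}, the $H^i\Sigma V=E^{n-r+i}(V^\vee)$ are finitely generated admissible Harish-Chandra modules. By Lemmas \ref{growth} and \ref{auslander},
\begin{equation}\label{bounds}
 H^i\Sigma V=0\ \text{ for }i<r-\Dim V,\qquad \Dim H^i\Sigma V\leq r-i .
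\end{equation}
Combining \eqref{ss}, \eqref{bounds} and (b) gives the following statement.
\begin{quote}
$(*)$ If $V\in\mathcal S$ and $h^a(V)\neq0$, there are $i\geq r-\Dim V$ and $V'\in\mathcal S$ such that $\Dim V'\leq r-i$ and $h^{a-i}(V')\neq0$.
\end{quote}
The functors $h^a$ vanish outside a bounded interval. We apply $(*)$ at both ends.

First suppose that $\mathcal S$ contains a module of dimension less than $r$. Choose such a module $V$ and a degree $a$ with $h^a(V)\neq0$, making $a$ as small as possible. In $(*)$ we then have $i>0$, and the pair $(V',a-i)$ contradicts our choice. So all modules in $\mathcal S$ have dimension at least $r$.

Next choose $V\in\mathcal S$ and $a$ with $h^a(V)\neq0$, making $a$ as large as possible. In $(*)$ we must have $i\geq0$. So $\mathcal S$ contains a module of dimension exactly $r$. In case (W) all modules in $\mathcal S$ have the same dimension by Lemma \ref{holonomic}, and this dimension is then $r$.

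It remains to show that every $V\in\mathcal S$ of dimension $r$ is cuspidal. By \eqref{bounds}, $\Sigma V$ has no cohomology in negative degrees, and its cohomology in positive degrees has dimension less than $r$. The latter is killed by $h^*$, by (b) and what we have just shown. So the composite
\[
 H^0\Sigma V\longrightarrow\Sigma V\xrightarrow{\ \eta\ }V
\]
is an isomorphism on $h^*$. It is therefore nonzero, and hence surjective. By Lemma \ref{auslander}, every proper quotient of $H^0\Sigma V$ has dimension less than $r$, so the composite is an isomorphism. Thus $V$ is a direct summand of $\Sigma V$. By biduality, $\End(\Sigma V)=\End_U(V^\vee)^{\mathrm{op}}$, which is a division ring. So $\eta$ is an isomorphism. By \eqref{tensor} and Theorem \ref{thmD}, $V$ is cuspidal.
\end{proof}

\subsection{Proof of Theorem \ref{thmP} and of Theorem \ref{thmW}(1), (2)}
The assertions on dimensions follow from Theorem \ref{thmD}, Section \ref{inert} and Lemma \ref{holonomic}. For (2), note that $T_0$ acts by a single character on every Harish-Chandra module in case (W), so Section \ref{inert} applies without assuming simplicity.

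Let $V_0$ be a simple admissible Harish-Chandra module, and let $N$ be the complex of Lemma \ref{test}. By Shapiro's lemma,
\begin{equation}\label{criterion}
 H_*(\fq_\lambda,Z\otimes N)\neq0\iff V_0\text{ is a subquotient of some }\Ind_{\lambda,j}Z .
\end{equation}
By \eqref{avHC}, these conditions hold for $\lambda=0$ and $Z=V_0$. Among the cocharacters for which they hold with some admissible $Z$, choose $\lambda$ minimizing $\dim\fh_\lambda+\dim K_\lambda$. We apply Proposition \ref{detect} to the Levi datum of $\lambda$ and to the complex
\[
 N_\lambda=C_\bullet(\fu_\lambda,N)\otimes\ext^{\mathrm{top}}\fh_\lambda .
\]
Up to reindexing, $h^*(Z)=H_*(\fq_\lambda,Z\otimes N)$. Condition (a) follows from \eqref{trans} and the minimality of $\lambda$.

Condition (b) holds in case (W) by Lemma \ref{holonomic}. In case (P), a finitely generated module for the Levi datum is a finite sum of eigenspaces of $\lambda$. So we may consider a module $Z$ on which $\lambda$ has a single weight. Apply Lemma \ref{types} to a type of $V_0$, and put $\ell(Y)=\dim(R\otimes Y)^{K_\lambda}$. This is a finite additive function on the subquotients $Y$ of $Z$, and $\ell(Y)=0$ implies $h^*(Y)=0$ by \eqref{criterion}.

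We argue by induction on $\ell(Z)$. If $\ell(Z)>0$, choose a submodule $Z_1$ with $\ell(Z_1)$ positive and minimal. We may assume that $Z_1$ is generated by its isotypic components of the types occurring in $R^*$. Then $\ell$ vanishes on every proper submodule of $Z_1$, and hence on their sum $Z_2$. So $Z_1/Z_2$ is simple and $h^*(Z_2)=0$. The induction hypothesis applies to $Z/Z_1$, and (b) follows.

Proposition \ref{detect} now gives a simple admissible cuspidal $Z$ with $h^*(Z)\neq0$. We conclude by \eqref{criterion}. \qed

\section{Finiteness and splitting for symplectic representations}\label{finiteness}
In this section we are in case (W).

\subsection{Two finiteness lemmas}

\begin{lemma}\label{indnil}
If $Z$ is nilpotent, then so is $\Ind_{\lambda,j}Z$.
\end{lemma}
\begin{proof}
It is admissible by Lemma \ref{types}. The module $X=U\otimes_{U(\fq_\lambda)}Z$ is the exterior product of $Z$ with a polynomial representation of a Weyl algebra, so it is holonomic. The actions of $\C[K]$, $\rho(\fk)$ and $W$ make $\C[K]\otimes X$ a module over $\mathcal D(K)\otimes W$. It is the twist of $\OO_K\boxtimes X$ by an automorphism of this algebra. It therefore has the same Gelfand--Kirillov dimension, and is holonomic. The $\Av_jX$ are the cohomology modules of its direct image along $K$, so they are holonomic too.
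\end{proof}

\begin{lemma}\label{onetype}
Only finitely many simple nilpotent modules contain a given type $\gamma$.
\end{lemma}
\begin{proof}
The Harish-Chandra module $P=W\otimes_{U(\fk)}\gamma$ represents the exact functor $\Hom_K(\gamma,-)$. Since $U(\fk)\to\End\gamma$ is surjective, so is $W^K\to\End(P)^{\mathrm{op}}$. Hence $V\mapsto\Hom_K(\gamma,V)$ sends the simple modules in question injectively to finite-dimensional simple $W^K$-modules. These factor through the quotient $B$ of $W^K$ in which the centre of $U(\fk)$ acts by the infinitesimal character of $\gamma$.

We use the following result of Etingof and Schedler \cite[Theorem 1.4]{ES}. A nonnegatively filtered algebra whose associated graded algebra is commutative and finitely generated, and whose spectrum has finitely many symplectic leaves, has finitely many finite-dimensional simple modules.

Let $\phi:M\to\fk^*$ be the moment map and $\mathcal N\subset\fk^*$ the nilpotent cone. The reduced spectrum of $\gr B$ is a closed Poisson subvariety of $Y=\phi^{-1}(\mathcal N)/\!/K$. By noetherian induction, it is enough to show that every irreducible closed Poisson subvariety $Y'\subset Y$ is generically symplectic. The argument is the usual one; compare \cite[\S2.3]{Lo}.

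Over a dense open subset of $Y'$, the closed orbits have representatives $m$ with a fixed stabilizer $H$ and with $\phi(m)$ in a fixed nilpotent orbit. At a general point, every tangent vector to $Y'$ therefore lifts to some $v\in M^H$ with $d\phi(v)\in\fk\cdot\phi(m)$. As $H$ is reductive, we can modify $v$ by an element of $\fk^Hm$ so that $d\phi(v)=0$. By Luna's slice theorem, the differentials at $m$ of the invariant functions span $((M/\fk m)^*)^H$. Their Hamiltonian vectors thus span $M^H\cap\ker d\phi_m$, which contains $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thmW}(3), (4)}
Nilpotent modules have finite length by Lemma \ref{holonomic}. By Corollary \ref{window} and Lemma \ref{onetype}, each Levi datum has finitely many simple nilpotent cuspidal modules. Here we use again that the inert torus acts by a fixed character. Up to conjugacy there are finitely many pairs $(\fq_\lambda,K_\lambda)$. So (3) follows from (1) and Lemma \ref{indnil}.

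Let $C$ be a simple nilpotent cuspidal module. By Theorem \ref{thmD} and biduality, $\RHom_U(C,U)$ is a shift of $C^\vee$. For every $\fh$-module $Y$ we get, up to reindexing,
\begin{equation}\label{exttor}
 \Ext^*_U(C,Y)\simeq H^*(\fh,Y\otimes C^\vee).
\end{equation}
The module $C^\vee$ is cuspidal, so $N=C^\vee$ satisfies condition (a) of Proposition \ref{detect}. Therefore
\begin{equation}\label{orth}
 \Ext^*_U(C,V)=0\quad\text{for every simple nilpotent non-cuspidal }V .
\end{equation}
The contragredient is an exact anti-equivalence onto the nilpotent modules for the opposite symplectic form and the character $-c$, and it preserves cuspidality. So extensions in the other direction split as well. Every nilpotent module is thus the direct sum of a \emph{cuspidal part}, all of whose composition factors are cuspidal, and a module with no cuspidal composition factor.

Let $\lambda$ be non-inert, let $Z$ be nilpotent, and put $X=U\otimes_{U(\fq_\lambda)}Z$. As $C^\vee$ is equivariant and cuspidal,
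\[
 H_*\big(\fh,(\C[K]\otimes X)\otimes C^\vee\big)\simeq\C[K]\otimes H_*(\fq_\lambda,Z\otimes C^\vee)=0 .
\]
By \eqref{exttor}, the complex $Y=C_\bullet(\fk,\C[K]\otimes X)$ satisfies $\RHom_U(C,Y)=0$ for every simple nilpotent cuspidal $C$. Suppose that some $\Ind_{\lambda,j}Z=H^{-j}(Y)$ has a nonzero cuspidal part. Take $j$ maximal, and take $C$ in the socle of this part. Then \eqref{orth} gives $\Ext_U^{-j}(C,Y)\neq0$, a contradiction. So no simple cuspidal module is a subquotient of $\Ind_{\lambda,j}Z$.

Conversely, suppose that a simple nilpotent module is not a subquotient of any such induced module. Then the cocharacter in (1) is inert, and \eqref{avHC} shows that the module is cuspidal. \qed

\section{The case of quivers}\label{quivers}
Let $Q$ be a loop-free quiver and $\dd$ a dimension vector. Let $E$ be the representation space, $K=\prod_i\GL_{\dd_i}$ and $M=T^*E$. Choose $c$ so that $\mu$ is the action by vector fields. Harish-Chandra modules are then the equivariant $\mathcal D$-modules on $E$, and $c\equiv\frac12\tr(\cdot,E)$ modulo characters of $K$. This class does not depend on the orientation of $Q$. We also have $c_\lambda\equiv\frac12\tr(\cdot,E_\lambda)$, where $E_\lambda$ is the fixed space of $\lambda$. Changing $c$ by a character of the group does not affect the underlying $W$-modules.

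\subsection{A computation at one vertex}
The following lemma rests on the geometric form of the relation $[e,f]=h$, as in \cite{BLM}.

\begin{lemma}\label{vertex}
Let $i$ be a vertex, let $v=\dd_i$, and let $w$ be the sum of the dimensions at the other ends of the arrows incident to $i$. If $w<2v$ and $(v,w)\neq(1,0)$, then no nonzero equivariant holonomic $\mathcal D$-module on $E$ is cuspidal.
\end{lemma}
\begin{proof}
We may assume that $i$ is a sink, so that $E=\Hom(\C^w,\C^v)\times E'$. Let $\lambda$ be the cocharacter of $\GL_v$ which scales the last row. It is not inert. For a $\mathcal D$-module $V$, the two complexes $C_\bullet(\fu_{\pm\lambda},V)$ compute, up to shifts, the $!$-restriction to the locus where the last row vanishes and the direct image along the last row. Suppose that both are zero and that $V\neq0$.

By equivariance, all $!$-fibres of $V$ at non-surjective matrices vanish. So $w\geq v$, and $V$ is the direct image of its restriction to the surjective matrices. This restriction is the pullback of a nonzero $\mathcal D$-module $F$ on $\Gr(v,w)\times E'$. Fix a point of $E'$ and $v-1$ independent rows, spanning $C\subset\C^w$. By base change, the pullback of $F$ to $\C^w\setminus C$ has no de Rham cohomology. By the Gysin sequence and boundedness, neither does the $!$-restriction of $F$ to $\PP(\C^w/C)$. In other words, the Radon transform $RF$ on $\Gr(v-1,w)\times E'$ is zero.

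Let $R'$ be the Radon transform in the opposite direction. The kernel of $R'R$ is the direct image of the structure sheaf under
\[
 \pi:\{(A,B,C):C\subset A\cap B\}\longrightarrow\Gr(v,w)\times\Gr(v,w),
\]
whose source is smooth and projective. If $w>v$, then $\pi$ is birational onto its image, and is an isomorphism onto it away from the diagonal. The diagonal has codimension $w-1$ in the image, and the fibres over it are $\PP^{v-1}$. Since $2(v-1)\geq w-1$, the top cohomology of these fibres cannot come from the intersection complex of the image. By the decomposition theorem and $\GL_w$-equivariance, the kernel has a direct summand which is a shift of the structure sheaf of the diagonal. This also holds when $w=v$, as the Grassmannian is then a point. So a shift of $F$ is a direct summand of $R'RF=0$, a contradiction.
\end{proof}

\subsection{Proof of Corollary \ref{corQ}}
Let $V$ be the $\mathcal D$-module corresponding to the perverse sheaf. Lusztig's nilpotent variety lies in the null cone of $T^*E$. So $V$ is admissible, by the proof of Lemma \ref{growth}(1) applied to the order filtration. By Theorem \ref{thmW}, $V$ is a subquotient of some $\Ind_{\lambda,j}Z$, where $Z$ is a simple cuspidal equivariant holonomic $\mathcal D$-module on $E_\lambda$ and $\dim E_\lambda=d(K_\lambda)$.

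The pair $(E_\lambda,K_\lambda)$ is attached to a loop-free quiver $Q'$, whose vertices are the nonzero weight spaces of $\lambda$ in the spaces $\C^{\dd_i}$. The dimension of its inert torus is the number of connected components of $Q'$. Let $\dd^1,\dots,\dd^s$ be the dimension vectors of these components. In terms of the Euler form, the equality $\dim E_\lambda=d(K_\lambda)$ reads
\[
 \sum_{k=1}^s\big(\langle\dd^k,\dd^k\rangle-1\big)=0 .
\]
An isolated vertex of dimension one contributes zero. If there are other components, one of them has $\langle\dd^k,\dd^k\rangle>0$. In the notation of Lemma \ref{vertex}, $2\langle\dd^k,\dd^k\rangle$ is the sum of $v(2v-w)$ over the vertices of that component. Some vertex then satisfies the hypotheses of the lemma, which contradicts the cuspidality of $Z$.

So $K_\lambda$ is a maximal torus, $E_\lambda=0$ and $Z=\C$. Let $E_+$ be the sum of the positive weight spaces of $\lambda$ in $E$. It is the space of representations preserving a complete graded flag, and the stabilizer of this flag is a Borel subgroup $B$. The module $W/W\fu_\lambda$ is the direct image of $\OO_{E_+}$. The $\Ind_{\lambda,j}Z$ are therefore the cohomology modules of the direct image of the structure sheaf under
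\[
 K\times E_+\longrightarrow K\times^BE_+\longrightarrow E .
\]
The direct image under the first map has constant cohomology. The second map is Lusztig's proper morphism for a complete flag type. Hence the composition factors of $\Ind_{\lambda,j}Z$ are Lusztig sheaves. \qed

\appendix
\section{Homological duality over enveloping algebras}
The algebra $U$ is Auslander regular and Cohen--Macaulay, since $\gr U$ is a polynomial ring in $n$ variables. We have used the following standard consequences; see \cite[Chapter 2]{Bj} and \cite{Le}.

\begin{lemma}\label{auslander}
The functor $\RHom_U(-,U)$ is a duality between the bounded derived categories of finitely generated left and right $U$-modules. Let $X\neq0$ be finitely generated, with $\Dim X=\delta$.
\begin{enumerate}
\item The least $q$ with $E^q(X)\neq0$ is $n-\delta$.
\item $\Dim E^q(X)\leq n-q$, and the associated variety of $E^q(X)$ is contained in that of $X$.
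\item If $X$ is simple, then $E^{n-\delta}(X)$ has dimension $\delta$, and all its proper quotients have smaller dimension.
\end{enumerate}
\end{lemma}

Here the zero module has dimension $-\infty$. For (3), note that by (1) and (2), $E^{n-\delta}$ induces an exact duality on modules of dimension at most $\delta$, modulo those of smaller dimension. So $E^{n-\delta}(X)$ is simple in the quotient category. It is also pure, meaning that it has no nonzero submodule of smaller dimension, and (3) follows.

\end{document}
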